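\documentclass{amsart}
\usepackage[inner=3cm,outer=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\BB}{\mathcal B}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\uu}{\mathbf u}
\newcommand{\rr}{\mathsf r}
\newcommand{\tu}{\tilde u}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\dd}{\partial}

\title[Wave maps at critical regularity]{A Finite Difference Scheme for the Wave Maps Equation at Critical Regularity}
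\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the constrained leapfrog (SHAKE) scheme for wave maps from $\R^{1+3}$ into a closed manifold converges in the scaling critical space $H^{3/2}\times H^{1/2}$, for data of any size and on every compact subinterval of the lifespan. The scheme is fully discrete, keeps the solution on the target, uses no frequency filter, and runs under the CFL condition of the linear wave equation. For critical data the error in the energy norm is $O(h^{1/3})$. For small data the scheme is bounded in the critical norm for all time, and it converges up to times $o(h^{-2})$. The proof combines a lattice gauge transform with a bilinear estimate which takes the place of the false endpoint Strichartz estimate.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M\subset\R^\ell$ be a smooth closed submanifold, and let $\Pi(y)$ be the orthogonal projection onto $T_yM$. We study the discretization of the wave maps equation
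\begin{equation}\label{WM}
\begin{cases}
\Pi(u)(\dd_t^2-\Delta)u=0\\
(u,\dd_tu)|_{t=0}=(u_0,v_0)
\end{cases}
\qquad(u:\R_t\times\R^3_x\to M).
\end{equation}
For the unit sphere this reads $\Box u=-u(|\dd_tu|^2-|\nabla u|^2)$. The finite element and finite difference methods of \cite{B,BFP,BLP,KW} converge along subsequences to weak solutions, which in three dimensions need not be unique \cite{W}. Convergence to rough strong solutions was recently obtained by Marsden, Rousset and Schratz \cite{MRS}. For the sphere and data in $H^s$, $3/2<s<2$, they prove that a filtered Lie splitting with step $\tau$ has error $O(\tau^{(s-s_1)/2})$ in $H^{s_1}$, where $\max\{3/2,2s-2\}<s_1<s$. Their scheme is continuous in space, discards all frequencies above $\tau^{-1/2}$, and does not keep the solution on the sphere.

The equation itself is well-posed at the scaling critical exponent $s=3/2$, by theorems of Tao \cite{Tao} and Tataru \cite{Tat2}. The purpose of this article is to bring the numerical theory to the same point, and to do so for a scheme that is used in practice. We treat the leapfrog scheme on a cubic grid, with a Lagrange multiplier enforcing the constraint. This is the SHAKE algorithm, proposed for wave maps and tested by Cohen and Verdier \cite{CV}; a close variant is used in \cite{PF} to compute blow-up. Our main results are Theorems \ref{thm:main} and \ref{thm:global}. In one space dimension, Brze\'zniak and Jendrej \cite{BJ} proved convergence of a characteristic scheme for absolutely continuous data. In higher dimensions we know of no earlier convergence result for wave maps in the critical Sobolev space.

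There are two obstacles at the critical exponent. The first is that the nonlinearity is not a perturbation of the linear equation, and has to be renormalized by a change of gauge. This depends on the geometry of the target, and it is here that we use the constraint. We construct a lattice gauge by transporting frames from one frequency to the next, as Tao does in the continuum. The resulting connection is a sum of holonomies of small quadrilaterals, and is therefore quadratic.

The second obstacle is the failure of the $L^2_tL^\infty_x$ Strichartz estimate. In the continuum it is overcome by null frame spaces \cite{Tat1}. These are adapted to the exact light cone, whereas lattice waves travel at a speed that depends on their frequency. We observe that the $L^2_tL^\infty_x$ norm is needed only to bound a product with a function of finite quadratic variation along the linear flow, and that for this purpose the missing estimate is true (Theorem \ref{thm:bil}). After that the argument has the simple form found by Shatah and Struwe \cite{SS2} and by Nahmod, Stefanov and Uhlenbeck \cite{NSU} in dimensions four and higher. In particular we need no discrete null form estimates.

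The spaces $U^2$ and $V^2$ that we use come from \cite{KT,HHK}. Candy and Herr \cite{CH} were the first to replace null frames by them for wave maps. They work in the critical Besov space $\dot B^{d/2}_{2,1}$, where no gauge is needed, and obtain their bilinear estimates from restriction theory. Ours has an elementary proof which is uniform in the mesh size.

\subsection{Theoretical background}
Fix $p\in M$. Let $\HH^s=H^s\times H^{s-1}$, and let $\MM^s$ be the set of pairs $\uu_0=(u_0,v_0)$ with values in $TM$ such that $(u_0-p,v_0)\in\HH^s$. The constant $p$ is subtracted whenever we take a norm. We write $u[t]=(u(t),\dd_tu(t))$ and $\dd u=(\dd_tu,\nabla u)$.

We call data, or solutions, \emph{smooth} if they lie in $\MM^k$ for every $k$. Smooth data have a smooth solution, which persists as long as its $\HH^3$ norm is bounded \cite{SS1}. Klainerman and Machedon \cite{KM2} proved local well-posedness for $s>3/2$. The norm $\|\dd u\|_{\dot H^{1/2}}$ is invariant under the symmetry $u\mapsto u(Lt,Lx)$, and it does not control $u$ in $L^\infty$. Global regularity for data small in this norm is due to Tao \cite{Tao} for spheres, to Krieger \cite{Kr} for surfaces, and to Tataru \cite{Tat2} for general targets. Large solutions can blow up \cite{Sh}.

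As in \cite{Tat2}, rough solutions are defined by approximation. A map with $u[\cdot]\in C([0,T];\MM^{3/2})$ is a \emph{strong solution} if $[0,T]$ is a finite union of closed intervals, on each of which $u[\cdot]$ is a uniform $\HH^{3/2}$ limit of smooth solutions. By continuous dependence, this class contains the $M$-valued solutions of \cite{KM2}.

\begin{theorem}[cf.\ \cite{Tao,Tat2}]\label{thm:lwp}
Each $\uu_0\in\MM^{3/2}$ has a unique maximal strong solution, defined on an interval $[0,T_{\max})$.
\end{theorem}

This formulation is recovered in Section \ref{sec:local}, so our proofs do not depend on the continuous critical theory.

\subsection{The scheme}
Let $0<h\le1$, $\tau=\kappa h$ and $t_n=n\tau$. The Courant number $\kappa$ is fixed and satisfies the usual strict CFL condition
\begin{equation}\label{CFL}
0<\kappa<1/\sqrt3 .
\end{equation}
On the grid $\tau\Z\times h\Z^3$, let $S_0,\dots,S_3$ be the forward shifts by one step. With $h_0=\tau$ and $h_1=h_2=h_3=h$, set
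\[
D_\al=\frac{S_\al-1}{h_\al},\qquad D_\al^-=\frac{1-S_\al^{-1}}{h_\al},\qquad
\Delta_h=\sum_{j=1}^3D_j^-D_j,\qquad \Box_h=D_0^-D_0-\Delta_h .
\]
We write $D=(D_0,\dots,D_3)$ and $D_x=(D_1,D_2,D_3)$. The scheme is
\begin{equation}\label{scheme}
\Pi(u_h)\Box_hu_h=0,\qquad u_h\in M .
\end{equation}
More precisely, for small $X\in T_yM$ let $\Gamma_y(X)$ be the point $z\in M$ near $y$ with $\Pi(y)(z-y)=X$. The iterates $u^n=u_h(t_n)$ are given by
\[
u^{n+1}=\Gamma_{u^n}\bigl(\Pi(u^n)(u^n-u^{n-1}+\tau^2\Delta_hu^n)\bigr).
\]
On the sphere $\Gamma_y(X)=X+\sqrt{1-|X|^2}\,y$, so the scheme is explicit. It is part of our results that the argument of $\Gamma$ stays small. Let $\rr$ be the nearest point projection onto $M$, and let $\bar f(x)$ be the mean of $f$ over the cube of side $h$ centered at $x$. We start from
\begin{equation}\label{start}
u^0=\rr(\bar u_0),\qquad u^1=\rr(\bar u_0+\tau\bar v_0).
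\end{equation}

For a grid function we put $f[t]=(f(t),D_0f(t))$. In Sobolev norms, a function on $h\Z^3$ is identified with its interpolant with Fourier support in $[-\pi/h,\pi/h]^3$.

\begin{theorem}\label{thm:main}
Let $3/2\le s<2$, let $\uu_0\in\MM^s$, and let $u$ be the maximal strong solution of \eqref{WM}. Let $T<T_{\max}$. For all sufficiently small $h$, the scheme \eqref{scheme}--\eqref{start} is well defined up to time $T$, and
\begin{equation}\label{conv}
\lim_{h\to0}\ \max_{t_n\le T}\|u[t_n]-u_h[t_n]\|_{H^{3/2}\times H^{1/2}}=0 .
\end{equation}
Moreover, with a constant $C$ independent of $h$,
\begin{equation}\label{rate}
\max_{t_n\le T}\|u[t_n]-u_h[t_n]\|_{H^\sigma\times H^{\sigma-1}}\le Ch^{\frac23(s-\sigma)},\qquad \tfrac12\le\sigma\le s .
\end{equation}
\end{theorem}

For small data we obtain a lattice version of the global theorem of Tao and Tataru, together with an error estimate valid for all time.

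\begin{theorem}\label{thm:global}
There is $\eps_0=\eps_0(M,\kappa)>0$ with the following property. Let $\uu_0\in\MM^{3/2}$ satisfy $\|(v_0,\nabla u_0)\|_{\dot H^{1/2}}\le\eps_0$. Then $T_{\max}=\infty$, and for all sufficiently small $h$ the scheme is defined for every $n\ge0$ and obeys
\[
\|Du_h(t_n)\|_{\dot H^{1/2}}\lesssim\eps_0,\qquad
\|u[t_n]-u_h[t_n]\|_{\dot H^1\times L^2}\le C\bigl(h^2(1+t_n)\bigr)^{1/6},
\]
with $C$ independent of $h$ and $n$. If $h^2T_h\to0$, then the error tends to zero in $\dot H^{3/2}\times\dot H^{1/2}$, uniformly for $t_n\le T_h$.
\end{theorem}

The exponent $2/3$ and the time scale $h^{-2}$ are those of the linear scheme, which shifts the phase of a wave of frequency $\xi$ by about $th^2|\xi|^3$. Three dimensions enter through the conformal $L^4$ Strichartz estimate and the decay rate $|t|^{-1}$, and we make no claim about dimension two.

Section \ref{sec:lin} introduces the function spaces and proves the dispersive estimate for the linear scheme. Section \ref{sec:bil} contains the substitute for the endpoint Strichartz estimate. In Section \ref{sec:gauge} we construct the gauge and estimate tangent vector fields along a lattice map. This one estimate yields both the uniform bounds and the stability of the scheme in Section \ref{sec:stab}. The local error is bounded in Section \ref{sec:local}, and the two theorems are proved in Section \ref{sec:proof}.

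\section{Discrete function spaces and linear estimates}\label{sec:lin}
Implicit constants may depend on $M$, $\kappa$ and $s$, but never on $h$. We work on time grids $I=\{t_0,\dots,t_{n_*}\}$ of length $|I|:=(n_*+1)\tau\le4$, and write $I^+=I\cup\{t_{n_*+1}\}$ and $I^\circ=I\setminus\{0\}$. If $f$ is defined on $I^+$, then $Df$ is defined on $I$ and $\Box_hf$ on $I^\circ$. Lebesgue norms use the weight $\tau$ in time and $h^3$ in space. We denote the $L^q_tL^r_x$ norm by $\|\cdot\|_{q,r}$ and put $\|\cdot\|_q=\|\cdot\|_{q,q}$. All maps into $M$ are assumed to lie in $p+L^2_x$ at each time.

Let $\chi$ be a smooth radial cut-off, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For dyadic $1\le\la\le1/h$ let $P_{\le\la}$ have symbol $\chi(\xi/\la)$, and for the first dyadic $\la>1/h$ let $P_{\le\la}=1$. Put $P_1=P_{\le1}$, $P_\la=P_{\le\la}-P_{\le\la/2}$, $f_\la=P_\la f$ and $f_{\le\la}=P_{\le\la}f$. For $\la\ge2$, let $\tilde P_\la$ be a similar multiplier supported where $|\xi|\simeq\la$, with $\tilde P_\la P_\la=P_\la$.

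The Bernstein, Sobolev and Littlewood--Paley inequalities hold uniformly in $h$. In particular $\|f\|_4^2\lesssim\sum\|f_\la\|_4^2$ and $\sum\|f_\la\|_{4/3}^2\lesssim\|f\|_{4/3}^2$. Also $\|D_xf_\la\|\simeq\la\|f_\la\|$ for $\la\ge2$, in any norm invariant under spatial shifts. We abbreviate
\[
[\la,\nu]=\min\{\la/\nu,\nu/\la\}.
\]

Fix $\gamma=\max\{1/4,s-3/2\}$ and $\theta\in(\gamma,1/2)$. A \emph{weight} is a positive nondecreasing function $m$ on $[1,\infty)$ such that $\la^{-\gamma}m(\la)$ is nonincreasing. The spaces $H^\sigma_m$ and $\HH^\sigma_m$ are defined by inserting $m(\langle\xi\rangle)$ in the Sobolev norms. We will use the weights $1$, $\la^{s-3/2}$ and
\[
m_\La(\la)=\min\{1,\la/\La\}^{1/4}.
\]

\begin{lemma}\label{lem:prod}
Let $\|g\|_{L^\infty_x}+\|D_xg\|_{L^3_x}+\|a\|_{L^3_x}\le K$. Then
\begin{gather*}
\|P_\nu(gf_\la)\|_{L^2_x}\lesssim K[\la,\nu]\|f_\la\|_{L^2_x},\qquad
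\|P_\nu(gf_\la)\|_{L^4_x}\lesssim K[\la,\nu]^{3/4}\|f_\la\|_{L^4_x},\\
\|P_\nu(af_\la)\|_{L^2_x}\lesssim K\min\{\la,\nu\}\|f_\la\|_{L^2_x}.
\end{gather*}
For every weight $m$, multiplication by $g$ on $H^{\pm1/2}_m$, and multiplication by $a$ from $H^{1/2}_m$ to $H_m^{-1/2}$, have norm $O(K)$.
\end{lemma}
\begin{proof}
The first two bounds are clear if $\la\simeq\nu$. Otherwise only the pieces $g_\mu$ with $\mu\simeq\max\{\la,\nu\}$ contribute. We then use $\|g_\mu\|_{L^3_x}\lesssim K/\mu$ with the inequalities of H\"older and Bernstein. The third bound follows from $\|f_\la\|_{L^6_x}\lesssim\la\|f_\la\|_{L^2_x}$ and duality. Since $\gamma<1/2$, Schur's test gives the last statement.
\end{proof}

Solutions of $\Box_hf=0$ are built from the propagators $e^{\pm it\om}$, where the Fourier multiplier $\om\ge0$ is defined by
\begin{equation}\label{omega}
\cos\tau\om(\xi)=1-3\kappa^2+\kappa^2\sum_{j=1}^3\cos h\xi_j,\qquad\tau\om\in[0,\pi].
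\end{equation}
By \eqref{CFL}, $\tau\om$ stays away from $\pi$. Hence $\om$ is smooth on the torus away from $0$, and
\begin{equation}\label{symb}
\tau^{-1}\sin\tau\om\simeq\om\simeq|\xi|,\qquad|\nabla\om|\lesssim1,\qquad|\nabla^2\om|\lesssim|\xi|^{-1}.
\end{equation}
As $h\la\to0$, the function $\la^{-1}\om(\la\eta)$ tends to $|\eta|$ smoothly on annuli. Where $\eta_j\ne0$, the Hessian of $|\eta|$ in the other two variables is positive definite. So there is $c_0>0$ such that for $h\la\le c_0$ the support of $\tilde P_\la$ is covered by $O(1)$ cubes of side $\simeq\la$, on each of which
\begin{equation}\label{hess}
\nabla^2_{\xi'}\om\gtrsim\la^{-1}\quad\text{for some pair $\xi'$ of the three coordinates.}
\end{equation}

The next estimate is related to the decay estimates of Schultz \cite{Sch} for lattice waves in continuous time.

\begin{lemma}\label{lem:disp}
For $\la\ge2$ and $t\in\tau\Z$ we have $\|e^{it\om}\tilde P_\la\|_{L^1_x\to L^\infty_x}\lesssim\la^3(1+\la|t|)^{-1}$.
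\end{lemma}
\begin{proof}
If $h\la\le c_0$, apply stationary phase in the variables $\xi'$ of \eqref{hess} and integrate trivially in the third.

If $h\la>c_0$, rescale to $h=1$ and put $\Omega=\tau\om$. Smooth symbols have summable kernels. It is therefore enough to show, for each point $\xi^*\ne0$ of the torus and cut-offs $\chi_j$ supported close to $\xi^*_j$, that
\[
G:=\int e^{i(x\cdot\xi+n\Omega(\xi))}\prod_{j=1}^3\chi_j(\xi_j)\,d\xi=O(|n|^{-1})
\]
uniformly in $x$. Let $\xi_0^*=\Omega(\xi^*)$. Take $\chi_0\in C_c^\infty(0,\pi)$ supported close to $\xi_0^*$, with $\chi_0(\Omega)=\sin\Omega$ on the support of the integrand. Writing the delta function of the surface \eqref{omega} as a Fourier integral, we get
\[
G=\frac1{2\pi}\int_\R e^{ir(1-3\kappa^2)}\prod_{\al=0}^3J_\al(r)\,dr,\qquad
J_\al(r)=\int e^{i(x_\al\zeta+rc_\al\cos\zeta)}\chi_\al(\zeta)\,d\zeta,
\]
where $x_0=n$, $c_0=-1$ and $c_j=\kappa^2$. Since $\sin\zeta\simeq1$ on the support of $\chi_0$, we have $J_0=O((|n|+|r|)^{-3})$ unless $|r|\simeq|n|$.

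Put $\delta_\al=\bigl|1-|x_\al|/|c_\al r|\bigr|$. We claim that
\begin{equation}\label{bessel}
|J_\al(r)|\lesssim|r|^{-1/2}(1+\delta_\al^{-1/4}),\qquad |r|\gtrsim1.
\end{equation}
Where $1-|\sin\zeta|\le\delta_\al/2$, the first derivative of the phase has size $\gtrsim\delta_\al|r|$. Elsewhere the second derivative has size $\gtrsim\delta_\al^{1/2}|r|$. Van der Corput's lemma thus gives \eqref{bessel} when $\delta_\al\ge|r|^{-2/3}$. It also gives $|J_\al|\lesssim|r|^{-1/3}$, which covers the remaining case.

Since $3\kappa^2\ne1$, equation \eqref{omega} shows that one of the four numbers $\cos\xi^*_\al$ is nonzero. For that index $|J_\al|\lesssim|r|^{-1/2}$. We apply \eqref{bessel} to the other three and use H\"older's inequality. As $\int_{|r|\simeq|n|}\delta_\al^{-3/4}dr\lesssim|n|$, this gives $|G|\lesssim|n|^{-1}$.
\end{proof}

For $f:I\to L^2_x$, let $\|f\|_{V^2}$ be the sum of $\|f\|_{\infty,2}$ and the supremum of $(\sum_k\|f(s_k)-f(s_{k-1})\|_{L^2_x}^2)^{1/2}$ over increasing sequences in $I$. An atom is a step function $\sum_k1_{I_k}\phi_k$, with disjoint intervals $I_k$ and $\sum\|\phi_k\|_{L^2_x}^2\le1$. Let $U^2$ be the corresponding atomic space, so that $\|f\|_{V^2}\lesssim\|f\|_{U^2}$. We set
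\[
U^2_\pm=e^{\pm it\om}U^2,\qquad V^2_\pm=e^{\pm it\om}V^2,\qquad\UU=U^2_++U^2_-,\qquad\VV=V^2_++V^2_-.
\]
Bounded spatial Fourier multipliers act boundedly on these spaces. The first two parts of the next lemma are discrete forms of facts from \cite{KT,HHK}.

\begin{lemma}\label{lem:UV}\leavevmode
\begin{enumerate}[label=(\Roman*)]
\item If $\|f\|_{V^2}\le1$, then $f=\sum_{j\ge0}f^j$, where $f^j$ is a step function with $O(4^j)$ steps and $\|f^j\|_{\infty,2}\lesssim2^{-j}$.
\item If $f(t)-e^{\pm i\tau\om}f(t-\tau)=\tau F(t)$ on $I^\circ$, then
\[
\|f\|_{U^2_\pm}\lesssim\|f(0)\|_{L^2_x}+\sup_{\|z\|_{V^2_\pm}\le1}\Bigl|\tau\sum_{t\in I^\circ}\langle F(t),z(t)\rangle\Bigr|.
\]
\item If $2<q\le\infty$ and $1/q+1/r=1/2$, then $\|f_\la\|_{q,r}\lesssim_q\la^{2/q}\|f_\la\|_\VV$.
\end{enumerate}
\end{lemma}
\begin{proof}
(I) Start a new step whenever $f$ has moved by $2^{-j}$ since the start of the current one. This approximates $f$ within $2^{-j}$ using at most $4^j+1$ steps. Now take differences of consecutive approximations.

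(II) After conjugating by the propagator we may take $\om=0$ and $f(0)=0$. By the Hahn--Banach theorem $\|f\|_{U^2}=\sum_t\langle f(t),\zeta(t)\rangle$, where $\sum_k\|\sum_{t\in I_k}\zeta(t)\|^2_{L^2_x}\le1$ for every partition into intervals. Then $z(t)=\sum_{t'\ge t}\zeta(t')$ has $V^2$ norm at most $2$, and we sum by parts.

(III) For $\la=1$ use Bernstein's inequality and $|I|\le4$. For free waves with $\la\ge2$, use Lemma \ref{lem:disp}, the $TT^*$ argument and the discrete Hardy--Littlewood--Sobolev inequality. The general case follows from (I), since $\sum_j2^{-j}4^{j/q}<\infty$.
\end{proof}

\section{Bilinear estimates}\label{sec:bil}
The following inequality would be immediate if Lemma \ref{lem:UV}(III) held at $(q,r)=(2,\infty)$. There is no restriction on the frequency of $z$.

\begin{theorem}\label{thm:bil}
For every $\la$ we have $\|a_\la z\|_2\lesssim\la\|a_\la\|_\UU\|z\|_\VV$.
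\end{theorem}

We begin with free waves, for which the continuous estimate goes back to \cite{KM1}.

\begin{lemma}\label{lem:free}
For $\la\ge2$ and any two signs,
\[
\|(e^{\pm it\om}\tilde P_\la f)(e^{\pm'it\om}g)\|_2\lesssim\la\|f\|_{L^2_x}\|g\|_{L^2_x}.
\]
\end{lemma}
\begin{proof}
Let $C$ be a large constant. The part of $g$ with frequency at most $C\la$ is handled by placing both factors in $L^4$. So assume that $\hat g$ is supported in $|\xi|\ge C\la$, which forces $h\la\lesssim1/C$. We may also assume that $\hat f$ is supported in one of the cubes $Q$ of \eqref{hess}.

Fix an output frequency $\zeta$, and consider $\Psi(\xi)=\om(\xi)\pm\om(\zeta-\xi)$ on $Q$. By \eqref{symb} the Hessian of the second term is $O(1/(C\la))$, so $\nabla^2_{\xi'}\Psi\gtrsim\la^{-1}$. On each square obtained by freezing the third coordinate, take polar coordinates $(\varrho,\varphi)$ about the point of the closed square where $\Psi$ is smallest. Then $\dd_\varrho\Psi\gtrsim\varrho/\la$ on the square, that is, $\varrho\,d\varrho\lesssim\la\,d\Psi$ along each ray. Integrating in $\varphi$ and in the third coordinate, we see that the image of Lebesgue measure on $Q$ under $\Psi$ has density $O(\la^2)$.

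The range of $\Psi$ has length $O(\la)$, which is less than $2\pi/\tau$. Parseval's identity in $n$ and the Cauchy--Schwarz inequality therefore give
\[
\tau\sum_{n\in\Z}\Bigl|\int_Qe^{it_n\Psi(\xi)}\hat f(\xi)\hat g(\zeta-\xi)\,d\xi\Bigr|^2\lesssim\la^2\int_Q|\hat f(\xi)\hat g(\zeta-\xi)|^2d\xi .
\]
It remains to integrate in $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bil}]
The case $\la=1$ follows from Bernstein's inequality, so let $\la\ge2$. First suppose that $z=\sum_{k=1}^J1_{I_k}e^{\pm'it\om}g_k$, with consecutive intervals $I_k$ and $\|g_k\|_{L^2_x}\le1$. We claim that the operator $Tf=z\,e^{\pm it\om}\tilde P_\la f$ satisfies
\begin{equation}\label{log}
\|T\|^2_{L^2_x\to L^2_{t,x}}\lesssim\la^2\log(2J).
\end{equation}
The block diagonal part $\sum_k1_{I_k}TT^*1_{I_k}$ has norm $O(\la^2)$ by Lemma \ref{lem:free}. Let $k(n)$ be the index of the interval containing $t_n$. By Lemma \ref{lem:disp} and $\|z\|_{\infty,2}\le1$, the rest of $\langle TT^*F,F\rangle$ is bounded by a constant times
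\[
\la^2\tau\sum_{k(n)<k(n')}\frac{\|F(t_n)\|_{L^2_x}\|F(t_{n'})\|_{L^2_x}}{n'-n}.
\]
As in the Rademacher--Menshov inequality, bisect $\{1,\dots,J\}$ repeatedly, and group the pairs $(n,n')$ according to the bisection which separates $k(n)$ from $k(n')$. In one group, $n$ and $n'$ range over two adjacent intervals. By Hilbert's inequality that group contributes $O(\la^2)$ times the squared $L^2$ norm of $F$ on their union. The unions belonging to one generation are disjoint, and there are $O(\log 2J)$ generations. This proves \eqref{log}.

For general $z\in V^2_{\pm'}$, apply \eqref{log} to each term of Lemma \ref{lem:UV}(I). Since $\sum_j2^{-j}\sqrt{1+j}<\infty$, the theorem follows when $a_\la$ is a free wave. Squaring and summing over steps gives it for atoms, and hence for $a_\la\in\UU$.
\end{proof}

We can now define substitutes for $L^2_tL^\infty_x$ and $L^1_tL^\infty_x$:
\[
\|a\|_{\WW_2}=\sup_{\|z\|_\VV\le1}\|az\|_2,\qquad
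\|a\|_{\WW_1}=\sup_{\|z\|_\VV,\|z'\|_\VV\le1}\|azz'\|_1 .
\]
These norms increase with $|a|$, are invariant under spatial shifts, and satisfy
\[
\|a\|_{\WW_q}\lesssim\|a\|_{q,\infty},\qquad\|ab\|_{\WW_1}\le\|a\|_{\WW_2}\|b\|_{\WW_2}.
\]
From now on $\La\in[1,1/h]$ is dyadic and $|I|\le4/\La$. The size of a solution will be measured by
\[
\|f\|_\BB^2=\sum_\la b_\la(f)^2,\qquad
b_\la(f)=m_\La(\la)\la^{1/2}\|f_\la\|_{\infty,2}+\|f_\la\|_4+\la^{-1/2}\|f_\la\|_{\WW_2}.
\]
The factor $m_\La$ allows this norm to be small for large data, once $\La$ is large. We have
\begin{gather}
b_\la(f)\lesssim m_\La(\la)\la^{1/2}\|f_\la\|_\UU,\label{B1}\\
h\|f\|_\infty\lesssim\|f\|_4\lesssim\|f\|_\BB\lesssim h^{-1}\|f\|_2 .\label{B2}
\end{gather}
For $\la\ge\La$, \eqref{B1} follows from Lemma \ref{lem:UV}(III) and Theorem \ref{thm:bil}. For $\la<\La$ it follows from Bernstein's inequality in space and H\"older's inequality in time. The outer bounds in \eqref{B2} are inverse inequalities on the grid.

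\section{Gauge transform and trilinear estimates}\label{sec:gauge}
A \emph{tangent field} along $u$ is a grid function $X\in L^2$ with $X=\Pi(u)X$. On $I^\circ$ we write $X^*=|X|+\sum_{\al,\pm}|S_\al^{\pm1}X|$. In the main result of this section, $u$ need not solve any equation.

\begin{theorem}\label{thm:tangent}
There is $\beta_*>0$ with the following property. Let $\La\ge1/\beta_*$, and let $u:I^+\times h\Z^3\to M$ satisfy $\|Du\|_\BB\le\beta_*$. Put $K_0=1+\|Du(0)\|_{L^3_x}$ and $K=1+\|Du\|_{\infty,3}$. Let $X$ be a tangent field along $u$.
\begin{enumerate}[label=(\Roman*)]
\item We have
\[
\max_{t\in I}\|X[t]\|_{\HH^{1/2}}+\|X\|_{L^4(I^+\times h\Z^3)}\lesssim K^2\bigl(\|X[0]\|_{\HH^{1/2}}+\|\Pi(u)\Box_hX\|_{L^{4/3}_{t,x}+L^1_tH^{-1/2}}\bigr).
\]
\item If $|\Pi(u)\Box_hX|\le VX^*$ on $I^\circ$ with $\|V\|_2\le\beta_*$, then for every weight $m$,
\[
\|X\|_{\infty,3}\lesssim K_0\|X[0]\|_{\HH^{1/2}},\quad
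\|X\|_{L^\infty_tH^{1/2}_m}\lesssim K^2\|X[0]\|_{\HH^{1/2}_m},\quad
\|X\|_\BB\lesssim K^2\|X[0]\|_{\HH^{1/2}_{m_\La}}.
\]
\end{enumerate}
\end{theorem}

\subsection{The gauge}
Extend $\Pi$ to a neighborhood of $M$ as $\Pi\circ\rr$, and let $\Pi^\perp=1-\Pi$. For nearby points $y,z$ we use the classical rotation between two projections \cite[I.4.6]{Kato},
\[
R(y,z)=\bigl(\Pi(y)\Pi(z)+\Pi^\perp(y)\Pi^\perp(z)\bigr)\bigl(1-(\Pi(y)-\Pi(z))^2\bigr)^{-1/2}.
\]
It is smooth and orthogonal, with $R(y,y)=1$ and $R(z,y)=R(y,z)^T$. Moreover
\begin{equation}\label{R}
R(y,z)X=\Pi(y)X+O(|y-z|^2|X|)\qquad\text{if }X=\Pi(z)X.
\end{equation}

\begin{proposition}\label{prop:gauge}
If $\beta=\|Du\|_\BB$ is small enough, there is a field $\Theta$ of orthogonal matrices on $I^+\times h\Z^3$ such that the connection $A$ defined by
\begin{equation}\label{A}
1+h_\al A_\al=\Theta^TR(u,S_\al u)S_\al\Theta
\end{equation}
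satisfies
\begin{gather}
\|A\|_{\WW_1}+\|A\|_4+\|D\Theta\|_4+\sup_{\la\ge2}\la\|P_\la A\|_2\lesssim\beta,\label{A1}\\
\|A(t)\|_{L^3_x}+\|D\Theta(t)\|_{L^3_x}\lesssim1+\|Du(t)\|_{L^3_x}.\label{A2}
\end{gather}
\end{proposition}
\begin{proof}
Put $c_\la=\sum_{\mu\le\la}(\mu/\la)^{1/2}b_\mu(Du)$, so that $\sum c_\la^2\lesssim\beta^2$. For $\la\ge\La$,
\begin{equation}\label{low}
\|Du_{\le\la}\|_\infty\lesssim\la c_\la,\qquad\|Du_{\le\la}\|_{\WW_2}\lesssim\la^{1/2}c_\la,\qquad\|Du_{\le\la}\|_4\lesssim\beta .
\end{equation}
As in \cite{SU}, we average $|u_{\le\la}(x)-u(x')|$ over $|x'-x|\le1/\la$ and find
\begin{equation}\label{dist}
\operatorname{dist}(u_{\le\la},M)\lesssim\la^{-1}\|D_xu_{\le\la}\|_{L^\infty_x}+\la^{3/2}\|u-u_{\le\la}\|_{L^2_x}\lesssim\beta .
\end{equation}
This bound, and those for spatial differences, extend from $I$ to $I^+$ because $S_0=1+\tau D_0$. We may therefore define
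\[
\Theta^\La=1,\qquad\Theta^\la=R(u_{\le\la},u_{\le\la/2})\Theta^{\la/2}\quad(\la>\La),
\]
and we let $\Theta$ be the last of these fields. Since all factors are orthogonal, induction gives $\|D_x^k\Theta^\la\|_\infty\le\|D_x^k\Theta^{\la/2}\|_\infty+C\la^k$ for $k=1$ and then for $k=2$. Thus $\|D_x^k\Theta^\la\|_\infty\lesssim\la^k$ for $k=1,2$.

Telescoping the expression $(\Theta^\la)^TR(u_{\le\la},S_\al u_{\le\la})S_\al\Theta^\la$ gives $A=\sum_{\la\ge\La}A^\la$, where
\[
h_\al A^\La_\al=R(u_{\le\La},S_\al u_{\le\La})-1,\qquad
h_\al A_\al^\la=(\Theta^{\la/2})^T\,\Phi\,S_\al\Theta^{\la/2}\quad(\la>\La).
\]
Here, with $y=u_{\le\la}$, $y'=u_{\le\la/2}$, $z=S_\al y$ and $z'=S_\al y'$,
\[
\Phi=R(y',y)R(y,z)R(z,z')-R(y',z').
\]
Regard $\Phi$ as a smooth function of $y'$ and the three small vectors
\[
y-y'=u_\la,\qquad z'-y'=h_\al D_\al u_{\le\la/2},\qquad(z-z')-(y-y')=h_\al D_\al u_\la .
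\]
It vanishes whenever two of them vanish. By Taylor's formula it is therefore a sum of three terms, each bilinear in a different pair of these vectors, with smooth coefficients. Hence for $\la>\La$, $A^\la_\al$ is a sum of bilinear expressions $G[\phi,\psi]$ with
\[
\phi\in\{u_\la,h_\al D_\al u_\la\},\qquad\psi\in\{D_\al u_{\le\la/2},D_\al u_\la\},\qquad\|D_x^kG\|_\infty\lesssim\la^k\quad(k\le2).
\]
The factor $\psi$ obeys the bounds \eqref{low}, while $\|\phi\|_4+\|\phi\|_{\infty,3}+\la^{-1/2}\|\phi\|_{\WW_2}\lesssim c_\la/\la$. Consequently
\[
\|A^\la\|_{\WW_1}+\|A^\la\|_4+\|A^\la\|_{\infty,3}\lesssim c_\la^2,\qquad\|D_x^kA^\la\|_2\lesssim\beta^2\la^{k-1}\quad(k=0,2).
\]
The first bound is summable. The second gives, for $\nu\ge2$,
\[
\sum_{\la>\La}\|P_\nu A^\la\|_2\lesssim\beta^2\sum_\la\la^{-1}\min\{1,\la^2/\nu^2\}\lesssim\beta^2/\nu .
\]

For the remaining piece we have $|A^\La|\lesssim|Du_{\le\La}|$. This gives the $L^4$ and $L^3_x$ bounds, and also $\|A^\La\|_{1,\infty}\lesssim|I|\La\beta\lesssim\beta$. In addition,
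\[
\|D_xA^\La\|_2\lesssim\|D_xDu_{\le\La}\|_2+\|Du_{\le\La}\|_4^2\lesssim\sum_{\mu\le\La}(\mu/\La)^{1/4}b_\mu(Du)+\beta^2\lesssim\beta .
\]
This proves the bounds on $A$. Those on $D\Theta$ follow, since \eqref{A} implies $|D\Theta|\lesssim|Du|+|A|$.
\end{proof}

\begin{lemma}\label{lem:tri}
Let $A$ satisfy \eqref{A1}, let $V\in L^2_{t,x}$, and let $\|w_\la\|_\VV,\|z_\nu\|_\VV\le1$. Then the spacetime pairings obey
\[
|\langle Vw_\la,z_\nu\rangle|\lesssim\|V\|_2(\la\nu)^{1/2}[\la,\nu]^\theta,\qquad
|\langle Aw_\la,z_\nu\rangle|\lesssim\beta[\la,\nu]^{1/2+\theta}.
\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:UV}(III) with $2/q=1/2+\theta$ to the factor of lower frequency, and with $2/q=1/2-\theta$ to the other. This bounds their product in $L^2$ and proves the first estimate. If $\la\simeq\nu$, the second follows from $\|A\|_{\WW_1}\lesssim\beta$. Otherwise only the pieces $P_\mu A$ with $\mu\simeq\max\{\la,\nu\}$ contribute, and we apply the first estimate with $V=P_\mu A$.
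\end{proof}

\subsection{Proof of Theorem \ref{thm:tangent}}
We treat both parts together by assuming
\[
\Pi(u)\Box_hX=F_1+F_2+O(VX^*),\qquad F_1\in L^{4/3}_{t,x},\quad F_2\in L^1_tH^{-1/2},\quad\|V\|_2\le\beta_* .
\]
Let $w=\Theta^TX$ and $v=(D_0+A_0)w$. By \eqref{R} and \eqref{A},
\[
\Theta^T\Pi(u)D_\al^-D_\al X=D_\al^-D_\al w+h_\al^{-1}\bigl(A_\al S_\al w+S_\al^{-1}(A_\al^Tw)\bigr)+O\bigl((|D_\al u|^2+|D^-_\al u|^2)w^*\bigr).
\]
Orthogonality of $1+h_\al A_\al$ means that $A_\al^T=-A_\al-h_\al A_\al^TA_\al$. The middle term is therefore
\[
A_\al D_\al w+D_\al^-(A_\al w)-S_\al^{-1}(A_\al^TA_\al w).
\]
We arrive at the system
\begin{equation}\label{system}
D_0w=v+f,\qquad D_0^-v=\Delta_hw+g,
\end{equation}
where $f=-A_0w$ and
\[
g=-A_0v+\sum_{j=1}^3\bigl(A_jD_jw+D_j^-(A_jw)\bigr)+\Theta^T(F_1+F_2)+O(V'w^*),\qquad\|V'\|_2\lesssim\beta_* .
\]
The last term can be written as a sum of shifts of $w$ multiplied by matrices of size $O(V')$. In it we replace $S_0w$ by $(1-\tau A_0)w+\tau v$, noting that $|\tau A_0|\le2$.

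Next we diagonalize \eqref{system}. Set
\[
y_\pm=v+\tau^{-1}(1-e^{\mp i\tau\om})w,\qquad w_\pm=y_\pm\pm iw .
\]
The term $\pm iw$ removes the degeneracy at frequency zero. Indeed $w_+-w_-=2i(1+\tau^{-1}\sin\tau\om)w$, and this symbol has size $\langle\xi\rangle$. Hence
\begin{equation}\label{x}
\la^{1/2}\|w_\la\|_\UU+\la^{-1/2}\|v_\la\|_\UU\lesssim x_\la:=\la^{-1/2}\sum_\pm\|P_\la w_\pm\|_{U^2_\pm}.
\end{equation}
Using $\tau^2\Delta_h=2\cos\tau\om-2$, one computes from \eqref{system} that
\[
\tau^{-1}(S_0-e^{\pm i\tau\om})w_\pm=S_0g+\bigl(\tau^{-1}(e^{\pm i\tau\om}-1)\pm i\bigr)f\pm iy_\mp .
\]
The multiplier acting on $f$ is $O(\langle\xi\rangle)$.

We apply $P_\nu$ and Lemma \ref{lem:UV}(II). Shifting a function by one time step, or cutting it off to a subinterval, increases its $V^2_\pm$ norm by at most a constant factor. By Lemma \ref{lem:tri} and \eqref{x}, the frequency $\la$ parts of $w$ and $v$ contribute to $x_\nu$ at most a constant times
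\[
\beta_*\Bigl(\bigl((\nu/\la)^{1/2}+(\la/\nu)^{1/2}\bigr)[\la,\nu]^{1/2+\theta}+[\la,\nu]^\theta\Bigr)x_\la\lesssim\beta_*[\la,\nu]^\theta x_\la .
\]
The factor $(\nu/\la)^{1/2}$ comes from $f$ and $D_j^-(A_jw)$, the factor $(\la/\nu)^{1/2}$ from $A_0v$ and $A_jD_jw$, and the last term from $V'$. The term $y_\mp$, placed in $L^1_tL^2_x$, contributes $O(|I|x_\nu)=O(\beta_*x_\nu)$. Thus
\begin{multline*}
x_\nu\lesssim\|P_\nu(w,v)(0)\|_{\HH^{1/2}}+\beta_*\sum_\la[\la,\nu]^\theta x_\la\\
+\|P_\nu(\Theta^TF_1)\|_{4/3}+\nu^{-1/2}\|P_\nu(\Theta^TF_2)\|_{1,2}.
\end{multline*}
Since $\theta>\gamma$, the sum can be absorbed in $\ell^2$ with any weight, once $\beta_*$ is small. Using Lemma \ref{lem:prod} for $F_2$, we obtain in the two cases of the theorem
\begin{align*}
\text{(I)}&\quad\|x\|_{\ell^2}\lesssim\|(w,v)(0)\|_{\HH^{1/2}}+\|F_1\|_{4/3}+K\|F_2\|_{L^1_tH^{-1/2}},\\
\text{(II)}&\quad\|mx\|_{\ell^2}\lesssim\|(w,v)(0)\|_{\HH^{1/2}_m}.
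\end{align*}

It remains to return to $X$. We have $X=\Theta w$ and $D_0X=(S_0\Theta)v+(D_0\Theta-(S_0\Theta)A_0)w$. By \eqref{A2} and Lemma \ref{lem:prod}, the $\HH^{1/2}_m$ norms of $X[t]$ and $(w,v)(t)$ agree up to a factor $O(1+\|Du(t)\|_{L^3_x})$. Also $|X|=|w|$ and $|S_0X|\lesssim|w|+\tau|v|$. Together with \eqref{x} and Lemma \ref{lem:UV}(III), this proves everything except the $\BB$ bound.

By \eqref{B1}, that bound follows from $b_\nu(\Theta w_\la)\lesssim K[\la,\nu]^{1/4}b_\la(w)$. For the first two components of $b_\nu$ this is Lemma \ref{lem:prod}. For the third, we use $\|P_\nu(\Theta w_\la)\|_{\WW_2}\lesssim\|w_\la\|_{\WW_2}$ when $\nu\gtrsim\la$. When $\nu\ll\la$, only frequencies $\simeq\la$ of $\Theta$ contribute, and
\[
\nu^{-1/2}\|P_\nu(\Theta w_\la)\|_{2,\infty}\lesssim(\nu/\la)\|D_x\Theta\|_4\|w_\la\|_4 .
\]
The proof is complete.\qed

\section{Error representation and stability}\label{sec:stab}
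Fix $\rho\in C_c^\infty(\R^\ell;\R^\ell)$ with $\rho(y)=y-\rr(y)$ near $M$. On $M$ we have $\rho=0$ and $d\rho=\Pi^\perp$. Taylor's formula gives a bilinear map $B(y,z)$, depending smoothly on $(y,z)\in\R^{2\ell}$, such that
\begin{equation}\label{normal}
\Pi^\perp(y)(z-y)=B(y,z)[z-y,z-y]\qquad(y,z\in M).
\end{equation}
In particular, every $M$-valued grid function satisfies
\begin{equation}\label{normal2}
|\Pi^\perp(u)\Box_hu|\lesssim\sum_\al\bigl(|D_\al u|^2+|D_\al^-u|^2\bigr).
\end{equation}

\begin{lemma}\label{lem:diff}
Let $u,\tu:I^+\times h\Z^3\to M$, where $u$ solves \eqref{scheme}, and let $\EE=\Pi(\tu)\Box_h\tu$. Split $Y=\tu-u$ into $X=\Pi(u)Y$ and $Z=\Pi^\perp(u)Y$. Let $g$ be the sum of the lengths of all forward and backward difference quotients of $u$ and $\tu$. Then
\begin{gather}
|D_\al Z|\lesssim(|D_\al u|+|D_\al\tu|)(|Y|+|S_\al Y|),\label{DZ}\\
\Pi(u)\Box_hX=\Pi(u)\EE+O(g^2Y^*).\label{rep}
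\end{gather}
\end{lemma}
\begin{proof}
The first bound follows from \eqref{normal} and the product rule. By \eqref{scheme} and \eqref{normal2},
\[
\Pi(u)\Box_hY=\Pi(u)\EE+(\Pi(u)-\Pi(\tu))\Pi^\perp(\tu)\Box_h\tu=\Pi(u)\EE+O(g^2|Y|).
\]
Also $\Box_hu=O(g^2)$, and hence $\Box_h(\Pi(u))=O(g^2)$ by Taylor's formula. Now apply the identity
\[
D_\al^-D_\al(ab)=(D_\al^-D_\al a)b+aD_\al^-D_\al b+D_\al a\,D_\al b+D_\al^-a\,D_\al^-b
\]
to $\Pi(u)Z=0$. With \eqref{DZ} this gives $\Pi(u)\Box_hZ=O(g^2Y^*)$, and \eqref{rep} follows.
\end{proof}

Given $E\ge1$, $\eps>0$ and a dyadic $\La\ge1/\beta_*$, we consider data satisfying
\begin{equation}\label{H}
\|\psi\|_{H^{1/2}}<E,\qquad\|\psi\|_{H^{1/2}_{m_\La}}<\eps,
\end{equation}
where $\psi=Du(0)$ on the grid and $\psi=\dd u(0)$ in the continuum. For any fixed $\psi\in H^{1/2}$, the second condition holds once $\La$ is large. Below, $C_E$ and $\eps(E)$ denote a large and a small constant depending on $E$, but not on $\eps$, $\La$ or $h$. We adjust them finitely many times.

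\begin{theorem}\label{thm:bounds}
Let $\eps\le\eps(E)$ and $h\le1/\La$, and let $u^0,u^1$ be $M$-valued and satisfy \eqref{H}. Then the solution $u$ of \eqref{scheme} is defined on $I^+$, where $I=\tau\Z\cap[0,2/\La]$. For every weight $m$,
\begin{equation}\label{bounds}
\|Du\|_\BB\le C_E\eps,\qquad\|Du\|_{L^\infty_tH^{1/2}_m}\le C_E\|Du(0)\|_{H^{1/2}_m}.
\end{equation}
\end{theorem}
\begin{proof}
We first examine one step. Let $f^\sharp$ be the sum of $|f|$ over the spatial grid points within two steps. If $h|Du(t_n)|$ is uniformly small, then $u^{n+2}$ is defined, and at time $t_n$
\begin{equation}\label{step}
|S_0Du|\lesssim(Du)^\sharp,\qquad D_0Du=\mathcal L\,Du+O\bigl(((Du)^\sharp)^2\bigr).
\end{equation}
Here $\mathcal L$ is a constant coefficient spatial difference operator with symbol $O(|\xi|)$. The first bound follows from the definition of the scheme. The second follows from $D_0D_ju=D_jD_0u$, from $D_0^2u=\sum_jD_j^-(D_ju+\tau D_jD_0u)+S_0\Box_hu$, and from \eqref{normal2}.

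Let $\beta_n$ be the $\BB$ norm of $Du$ on $\{t_0,\dots,t_n\}$. A function supported at one time is a multiple of an atom, so by \eqref{B1} its $\BB$ norm is controlled by its $H^{1/2}_{m_\La}$ norm. Hence $\beta_0\lesssim\eps$. Suppose that $t_n\le2/\La$ and $\beta_n\le\delta$, where $\delta$ is small and independent of $E$. By \eqref{B2} the next step is defined, and \eqref{step} gives
\begin{equation}\label{grow}
\beta_{n+1}\lesssim\beta_n+h^{1/2}\|Du(t_n)\|^2_{L^4_x}\lesssim\beta_n .
\end{equation}

We now improve the bound on $\beta_n$. The shift $S_\al u$ also solves the scheme. Apply Lemma \ref{lem:diff} with $\tu=S_\al u$, and put $X_\al=\Pi(u)D_\al u$ and $Z_\al=\Pi^\perp(u)D_\al u$. By \eqref{normal},
\[
|Z_\al|\lesssim h|D_\al u|^2,\qquad|D_\al u|\le2|X_\al|.
\]
Thus $|\Pi(u)\Box_hX_\al|\le VX_\al^*$ with $\|V\|_2\lesssim\beta_n^2$. By \eqref{step},
\[
D_0X_\al=\Pi(u)(\mathcal L\,Du)_\al+O\bigl(((Du)^\sharp)^2\bigr).
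\]
At time $0$ the error is a sum of shifts of $Du$ with coefficients of size $O(E)$ in $L^3_x$. So Lemma \ref{lem:prod} gives $\|X_\al[0]\|_{\HH^{1/2}_m}\le C_E\|Du(0)\|_{H^{1/2}_m}$.

The first estimate of Theorem \ref{thm:tangent}(II), which involves only $K_0$, now shows that $K\le C_E$. The other two then bound $X_\al$ as in \eqref{bounds}. For the normal part, Lemma \ref{lem:prod} and \eqref{B2} give
\[
\|Z_\al\|_{H^{1/2}_m}\lesssim h^{-1}\|Z_\al\|_{H^{-1/2}_m}\lesssim K\|X_\al\|_{H^{1/2}_m},\qquad\|Z_\al\|_\BB\lesssim\|Du\|_4^2\lesssim\beta_n^2 .
\]
Hence $\beta_n\le C_E\eps$, and \eqref{bounds} holds up to time $t_n$. If $\eps(E)$ is small, then \eqref{grow} gives $\beta_{n+1}\le\delta$, which closes the induction.
\end{proof}

In the stability estimate, the comparison map needs only Lebesgue bounds. The two maps need not be close in $L^\infty$.

\begin{theorem}\label{thm:stab}
For each $K\ge1$ there is $\delta(K)>0$ with the following property. Let $\La\ge1/\beta_*$, and let $u$, $\tu$ and $\EE$ be as in Lemma \ref{lem:diff}, with
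\[
\|Du\|_{\infty,3}+\|D\tu\|_{\infty,3}\le K,\qquad\|Du\|_\BB+\|D\tu\|_4\le\delta(K).
\]
Then
\[
\max_{t\in I}\|\tu[t]-u[t]\|_{\HH^{1/2}}\lesssim_K\|\tu[0]-u[0]\|_{\HH^{1/2}}+\|\EE\|_{L^1_tH^{-1/2}}.
\]
\end{theorem}
\begin{proof}
We first show that at each time in $I^+$,
\begin{equation}\label{YX}
\|Y\|_{L^q_x}\lesssim K\|X\|_{L^q_x}\qquad(q=2,3,4).
\end{equation}
By \eqref{normal} there is $r_0>0$ such that $|Y|\le2|X|$ wherever $|Y|\le4r_0$. Let $f=\varphi(|Y|)$, where $\varphi\ge0$ is Lipschitz, vanishes on $[0,2r_0]$ and equals $1$ on $[3r_0,\infty)$. Then $|Y|\lesssim|X|+f$, and $f$ has finite support. By \eqref{B2} we may assume $h|D_xY|\le r_0$. So wherever $D_xf\ne0$ we have $r_0\le|Y|\le4r_0$, and hence $|X|\ge r_0/2$. Therefore $|D_xf|\lesssim|D_xY||X|$. The discrete Sobolev inequality with $1/r=1/q+1/3$ gives $\|f\|_{L^q_x}\lesssim\|D_xf\|_{L^r_x}\lesssim K\|X\|_{L^q_x}$, proving \eqref{YX}.

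Since $L^{3/2}_x\subset H^{-1/2}$, \eqref{DZ} implies
\[
\|Z[t]\|_{\HH^{1/2}}\lesssim\|Z\|_{L^2_x}+\|DZ\|_{L^{3/2}_x}\lesssim\|Y\|_{L^2_x}+K\bigl(\|Y\|_{L^3_x}+\|S_0Y\|_{L^3_x}\bigr).
\]
The right side is $\lesssim_K\|Y[t]\|_{\HH^{1/2}}$, and by \eqref{YX} it is also $\lesssim_K\|X[t]\|_{\HH^{1/2}}$. So these two norms are comparable. Finally, apply Theorem \ref{thm:tangent}(I) to \eqref{rep}. The term $\Pi(u)\EE$ is bounded by Lemma \ref{lem:prod}. The other term satisfies
\[
\|g^2Y^*\|_{4/3}\lesssim K\delta(K)^2\|X\|_{L^4(I^+\times h\Z^3)}
\]
by \eqref{YX}, and is absorbed.
\end{proof}

\section{Local error analysis}\label{sec:local}
A critical solution need not be continuous, so we cannot insert it into the scheme. In the manner of Bona and Smith \cite{BS}, we insert the solution with regularized data instead. The bounds needed for that solution are obtained from the scheme itself.

Let $\mathcal I_hf$ be the restriction of $f$ to the grid. Poisson summation and the Sobolev inequality on each cell give
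\begin{equation}\label{sample}
\|\mathcal I_hf-f\|_{H^\sigma}\lesssim h^2\|f\|_{H^{\sigma+2}}\quad(\sigma\ge0),\qquad
\|\mathcal I_hf\|_{L^q}\lesssim\sum_{j\le2}h^j\|\dd^jf\|_{L^q}.
\end{equation}
We use the second bound for $L^3$ in space and for $L^4$ in spacetime.

Let $\QQ^r_l$ be the class of finite sums of products
\[
G(u)\,\dd_x^{k_1}\dd u\cdots\dd_x^{k_n}\dd u,\qquad G\text{ smooth},\quad n\ge l,\quad\sum_i(k_i+1)=r,
\]
ordered so that $k_1\ge k_2\ge\cdots$. A smooth wave map satisfies $\Box u=\Pi^\perp(u)\Box u\in\QQ^2_2$. Hence space and time derivatives both map $\QQ_l^r$ into $\QQ_l^{r+1}$.

\begin{proposition}\label{prop:smooth}
Let $\eps\le\eps(E)$. Smooth data satisfying \eqref{H} have a smooth solution on $[0,2/\La]$. For every weight $m$,
\begin{gather}
\|\dd u\|_4\le C_E\eps,\qquad\|\dd u\|_{L^\infty_tH^{1/2}_m}\le C_E\|\dd u(0)\|_{H^{1/2}_m},\label{c1}\\
\|\dd u\|_{L^\infty_tH^{11/2}}\le C_E\bigl(\La^5+\|\dd u(0)\|_{H^{11/2}}\bigr).\label{c2}
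\end{gather}
Any two such solutions $u,u'$ satisfy
\begin{equation}\label{c3}
\|u[t]-u'[t]\|_{\HH^{1/2}}\le C_E\|u[0]-u'[0]\|_{\HH^{1/2}}.
\end{equation}
\end{proposition}
\begin{proof}
Let $T'\le2/\La$ be less than the lifespan, and let $\tu=\mathcal I_hu$ on $[0,T']$. Let $u_h$ solve \eqref{scheme} with the same first two values as $\tu$. For small $h$, Theorem \ref{thm:bounds} applies and gives $\|Du_h\|_4\le C_E\eps$ and $\|Du_h\|_{\infty,3}\le C_E$.

Suppose that $\dd u$ obeys these two bounds on $[0,T']$ with $2C_E$ in place of $C_E$. The residual of $\tu$ is $O(h^2)$ in $L^\infty_tL^2_x$, with a constant depending on $u$. By Theorem \ref{thm:stab}, $\tu[t]-u_h[t]=O(h^2)$ in $\HH^{1/2}$. Inverse inequalities and \eqref{B2} then give
\[
\|D(\tu-u_h)\|_\BB+\|D(\tu-u_h)\|_{L^\infty_tH^1}=O(h^{1/2}).
\]
Letting $h\to0$, we find that $\dd u$ obeys the two bounds with $C_E$. By continuity in $T'$ they hold on all of $[0,T']$, and the same limit gives \eqref{c1}. Applying Theorem \ref{thm:stab} to $u_h$ and $\mathcal I_hu'$ gives \eqref{c3}.

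We also have $\|D\tu\|_\BB\le\beta_*$ for small $h$. So we may apply Theorem \ref{thm:tangent}(I) to the restriction of a smooth tangent field $X$ along $u$, placing $(\Box_h-\Box)X=O(h^2)$ in $L^1_tL^2_x$. If $\Pi(u)\Box X$ has all its derivatives in $L^{4/3}$, the Riemann sums converge and
\begin{equation}\label{clin}
\|X\|_{L^\infty_tH^{1/2}}+\|X\|_4\lesssim_E\|X[0]\|_{\HH^{1/2}}+\|\Pi(u)\Box X\|_{4/3}.
\end{equation}

It remains to prove \eqref{c2} on $[0,T']$, which also shows that the solution reaches time $2/\La$. Define $\mu\ge\La$ by
\[
\mu^5=\La^5+\|\dd u\|_{L^\infty_tH^{11/2}}+\|\dd_x^5\dd u\|_4 .
\]
By interpolation and \eqref{c1},
\begin{equation}\label{GN1}
\|\dd_x^k\dd u\|_{\infty,3}\lesssim_E\mu^k,\qquad\|\dd_x^k\dd u\|_4\lesssim_E\eps^{1-k/5}\mu^k\qquad(0\le k\le5).
\end{equation}
The $H^{1/2}$ norm of $P_\la\dd u$ is $\lesssim_E\eps(\mu/\la)^{1/4}$ for $\la\le\mu$, and $\lesssim_E\min\{\eps,(\mu/\la)^5\}$ for $\la\ge\mu$. Bernstein's inequality therefore gives
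\begin{equation}\label{GN2}
\|\dd_x^k\dd u\|_{\infty,q}\lesssim_E\eps^{1/5}\mu^{k+1-3/q}\qquad(0\le k\le2,\ q=6,\infty).
\end{equation}

Let $Y$ be a component of $\dd_x^5\dd u$, and split it into $X=\Pi(u)Y$ and $Z=\Pi^\perp(u)Y$. Differentiating $\Pi^\perp(u)\dd u=0$ shows that $Z\in\QQ^6_2$. Differentiating $\Pi(u)\Box u=0$ shows that $\Pi(u)\Box Y\in\QQ_3^8$. Applying $\Box$ to $\Pi(u)Z=0$ shows that $\Pi(u)\Box Z\in\QQ^8_3$. Thus $\Pi(u)\Box X\in\QQ_3^8$. Placing the first three factors in $L^4$ and the others in $L^\infty$, we get
\[
\|\Pi(u)\Box X\|_{4/3}\lesssim_E\eps^2\mu^5 .
\]
Placing the first factor of $Z$ in $L^4$ gives $\|Z\|_4\lesssim_E\eps^{1/5}\mu^5$. Placing the first two factors in $L^3_x$ and $L^6_x$ bounds $Z$ and $\dd_xZ$ in $L^2_x$ by $C_E\eps^{1/5}\mu^{9/2}$ and $C_E\eps^{1/5}\mu^{11/2}$. Hence $\|Z\|_{H^{1/2}}\lesssim_E\eps^{1/5}\mu^5$.

Finally, $\dd_tX$ is a sum of terms $\Pi(u)\dd_x^6\dd u$ and an element of $\QQ^7_2$. At $t=0$ we bound the latter in $L^{3/2}_x$, with two factors in $L^3_x$. At that time the fixed time bounds in \eqref{GN1}--\eqref{GN2} hold with $\mu^5$ replaced by $\mu_0^5=\La^5+\|\dd u(0)\|_{H^{11/2}}$. Hence $\|X[0]\|_{\HH^{1/2}}\lesssim_E\mu_0^5$. Now \eqref{clin} gives $\mu^5\lesssim_E\mu_0^5+\eps^{1/5}\mu^5$, and \eqref{c2} follows.
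\end{proof}

For $N\ge1$ we regularize the data by setting
\[
\uu_0^N=\bigl(\rr(P_{\le N}u_0),\,\Pi(P_{\le N}u_0)P_{\le N}v_0\bigr),\qquad
\delta_N=\sup_\la[\la,N]^{1/4}\|P_\la\uu_0\|_{\HH^{3/2}},
\]
where the multipliers now act on $\R^3$. Note that $\delta_N\to0$ uniformly on compact subsets of $\MM^{3/2}$.

\begin{lemma}\label{lem:reg}
Let $\uu_0\in\MM^s$ and let $\delta_N$ be small enough. Then $\uu_0^N$ is well defined and smooth. For $r\ge s$,
\[
\|\uu_0^N-\uu_0\|_{\HH^{1/2}}\lesssim N^{1/2-s},\qquad
\|\uu_0^N\|_{\HH^r}\lesssim N^{r-s},\qquad
\|\uu_0^N-P_{\le N}\uu_0\|_{\HH^{3/2}}\lesssim\delta_N,
\]
with constants depending only on $r$ and a bound for $\|\uu_0\|_{\HH^s}$.
\end{lemma}
\begin{proof}
Write $(a,b)=P_{\le N}\uu_0$ and $\eta=\min\{\delta_N,N^{3/2-s}\}$. As in \eqref{dist}, $\operatorname{dist}(a,M)\lesssim\delta_N$. The $\HH^r$ norm of $\uu_0-(a,b)$ for $r\le1/2$, and that of $(a,b)$ for $r\ge2$, are $O(\eta N^{r-3/2})$. It suffices to prove the same bound, for all $r\ge1/2$, for the correction $(\rho(a),\Pi^\perp(a)b)$.

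We have $|\rho(a)|\le|a-u_0|$, so $\|\rho(a)\|_{L^2}\lesssim\eta N^{-3/2}$. Since $\Pi^\perp(u_0)v_0=0$,
\[
\|\Pi^\perp(a)b\|_{H^{-1/2}}\lesssim\|b-v_0\|_{H^{-1/2}}+\|a-u_0\|_{L^3}\|v_0\|_{L^3}\lesssim\eta N^{-1}.
\]
For $r\ge4$ the bound follows from the Moser estimates, because $\|a\|_{L^\infty}\lesssim1$ and $\|b\|_{L^\infty}\lesssim N$. We conclude by interpolation.
\end{proof}

We can now recover Theorem \ref{thm:lwp}. Let $\uu_0\in\MM^{3/2}$ satisfy \eqref{H}, and take smooth data converging to it in $\HH^{3/2}$, for instance $\uu_0^N$. By \eqref{c3} the solutions are Cauchy in $C([0,2/\La];\HH^{1/2})$. By \eqref{c1} with the weights $m_\mu$, $\mu\to\infty$, their high frequency tails are uniformly small in $\HH^{3/2}$. They therefore converge in $C([0,2/\La];\HH^{3/2})$, to a limit which does not depend on the approximation. This gives existence and uniqueness of strong solutions. The limit inherits \eqref{c3}, and \eqref{c1} for bounded weights. If $\uu_0\in\MM^s$, the weight $\la^{s-3/2}$ shows that it is bounded in $\HH^s$.

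\begin{lemma}\label{lem:local}
Let $N=h^{-2/3}$ with $h\le1/(2\La)$. Let $\uu_0$ be as in Lemma \ref{lem:reg}, and suppose that $\uu_0^N$ satisfies \eqref{H} with $\eps\le\eps(E)$. Let $u^N$ be its solution, and let $\tu=\mathcal I_hu^N$ and $I=\tau\Z\cap[0,1/\La]$. Then
\begin{gather*}
\|D\tu\|_4\le C_E\eps+Ch^{1/6},\qquad\|D\tu\|_{\infty,3}\le C_E+Ch^{1/6},\\
\|\Pi(\tu)\Box_h\tu\|_{L^1_tH^{-1/2}}+\max_{t\in I}\|\tu[t]-u^N[t]\|_{\HH^{1/2}}\le CN^{1/2-s},
\end{gather*}
where $C$ depends only on $E$, $\La$ and a bound for $\|\uu_0\|_{\HH^s}$.
\end{lemma}
\begin{proof}
Write $u=u^N$ and $\eta=N^{3/2-s}$. By Proposition \ref{prop:smooth} and Lemma \ref{lem:reg}, at each time
\[
\|P_\la\dd u\|_{H^{1/2}}\lesssim\eta\min\{(N/\la)^{s-3/2},(N/\la)^5\},\qquad\|\dd u\|_{H^{1/2}}\lesssim1 .
\]
Since $s<2$, it follows that $\|\dd_x^k\dd u\|_{L^q_x}\lesssim\eta N^{k+1-3/q}$ whenever $q\ge2$ and $1/2\le k+1-3/q<5$. A spacetime derivative $\dd^ru$ is a sum of terms $\dd_x^{r-1}\dd u$ and an element of $\QQ_2^r$. We estimate the latter in $L^2_x$ or $L^{3/2}_x$ as before, and obtain
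\begin{equation}\label{der}
\|\dd^ru\|_{L^2_x}\lesssim N^{r-s}\quad(2\le r\le6),\qquad\|\dd^4u\|_{H^{-1/2}}\lesssim N^{7/2-s},\qquad\|\dd^2u\|_{H^{-1/2}}\lesssim1 .
\end{equation}

The quotient $D_\al u$ is an average of translates of $\dd_\al u$. By \eqref{der}, $h^j\|\dd^{j+1}u\|_{L^q_x}\lesssim h^jN^{j+1/4}\le h^{1/6}$ for $j=1,2$ and $q=3,4$. So \eqref{sample} and \eqref{c1} give the bounds on $D\tu$.

The residual equals $\Pi(\tu)\mathcal I_h(\Box_h-\Box)u$. By Taylor's formula, $(\Box_h-\Box)u$ is $h^2$ times a combination of averages of translates of $\dd^4u$. By Lemma \ref{lem:prod}, \eqref{sample} and \eqref{der}, the $H^{-1/2}$ norm of the residual is at most a constant times
\[
h^2\bigl(N^{7/2-s}+h^2N^{6-s}\bigr)\lesssim N^{1/2-s},
\]
because $h^2=N^{-3}$. In the same way,
\[
\|\tu[t]-u[t]\|_{\HH^{1/2}}\lesssim h\sup_t\|\dd^2u\|_{H^{-1/2}}+h^2\sup_t\|u[t]\|_{\HH^3}\lesssim N^{-3/2}+N^{-s}\lesssim N^{1/2-s}.\qedhere
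\]
\end{proof}

The last source of error is the choice of starting values.

\begin{lemma}\label{lem:start}
Let $\uu_0\in\MM^s$. For small $h$ the values \eqref{start} are defined, and $u_h[0]\to\uu_0$ in $\HH^{3/2}$. Moreover
\[
\|u_h[0]-\uu_0\|_{\HH^{1/2}}\lesssim h,\qquad\|u_h[0]\|_{\HH^s}\lesssim1,
\]
with constants depending only on a bound for $\|\uu_0\|_{\HH^s}$.
\end{lemma}
\begin{proof}
On $[-\pi/h,\pi/h]^3$ the Fourier transform of $\bar f$ is $\sum_{k\in\Z^3}a_k(h\xi)\hat f(\xi+2\pi k/h)$. The coefficients are products of sinc functions, with $\sum a_k^2=1$ and $1-a_0(h\xi)=O(h^2|\xi|^2)$. By the Cauchy--Schwarz inequality,
\[
\|\bar f\|_{H^\sigma}\lesssim\|f\|_{H^\sigma}\quad(\sigma\ge0),\qquad\|\bar f-f\|_{H^\sigma}\lesssim h\|f\|_{H^{\sigma+1}}\quad(\sigma\ge-1/2).
\]
With a density argument, this proves all three claims for $(\bar u_0,\bar v_0)$ in place of $u_h[0]$.

Let $g^2$ be the cell average of $|\nabla u_0|^2+|v_0|^2$. By Poincar\'e's inequality, $\operatorname{dist}(\bar u_0,M)+\tau|\bar v_0|\lesssim hg$. This tends to zero uniformly, since $\nabla u_0,v_0\in L^3$. Expand the identities $\rho(u_0)=0$ and $d\rho(u_0)v_0=0$ about $\bar u_0$, and average over a cell. This gives $|\rho(\bar u_0)|\lesssim h^2g^2$ and $|d\rho(\bar u_0)\bar v_0|\lesssim hg^2$. Consequently
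\[
u_h[0]-(\bar u_0,\bar v_0)=\bigl(O(h^2g^2),O(hg^2)\bigr).
\]
By inverse inequalities this pair is $O(h\|g\|_{L^3}^2)$ in $\HH^{1/2}$ and $O(h^{2-s}\|g\|_{L^4}^2)$ in $\HH^s$. Since $H^{s-1}\subset L^{6/(5-2s)}$, another inverse inequality gives $\|g\|_{L^6}\lesssim h^{s-2}$. Thus $\|g\|^2_{L^4}\le\|g\|_{L^3}\|g\|_{L^6}\lesssim h^{s-2}$. Finally, the $\HH^{3/2}$ norm of the pair is controlled by $h^{1/2}\|g\|_{L^4}^2\le\|g\|_{L^3}^{3/2}\|hg\|_{L^\infty}^{1/2}\to0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
Put $e(t)=u[t]-u_h[t]$ and $N=h^{-2/3}$. We first consider a single short interval. Suppose that $u[0]$, its regularization and $u_h[0]$ all satisfy \eqref{H} with $\eps\le\eps(E)$. For small $h$, Theorem \ref{thm:bounds} and Lemma \ref{lem:local} allow us to apply Theorem \ref{thm:stab} to $u_h$ and $\mathcal I_hu^N$. We compare $u^N$ with $u$ by \eqref{c3} and Lemma \ref{lem:reg}. The result is
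\begin{equation}\label{one}
\max_{t_n\le1/\La}\|e(t_n)\|_{\HH^{1/2}}\le C\bigl(\|e(0)\|_{\HH^{1/2}}+h^{\frac23(s-\frac12)}\bigr).
\end{equation}
The constant and the threshold for $h$ depend only on $E$, $\eps$, $\La$ and a bound for $\|u[0]\|_{\HH^s}$. Next, split $e$ at a frequency $\mu\ge1$, and use \eqref{bounds} and \eqref{c1} with the weight $m_\mu$. For $t_n\le1/\La$ this gives
\begin{equation}\label{tail}
\|e(t_n)\|_{\HH^{3/2}}\lesssim_E\mu\|e(t_n)\|_{\HH^{1/2}}+\|e(0)\|_{\HH^{3/2}}+\|\dd u(0)\|_{H^{1/2}_{m_\mu}}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The set $\mathcal C=\{u[t]:0\le t\le T\}$ is compact in $\MM^{3/2}$. Choose $E$, then $\eps=\eps(E)$, and then $\La$, so that \eqref{H} holds on an $\HH^{3/2}$ neighborhood of $\mathcal C$. This includes grid data in the neighborhood, because the symbol of $D_j$ is bounded by $|\xi_j|$. By Lemma \ref{lem:reg}, the neighborhood contains the regularizations of all elements of $\mathcal C$ once $h$ is small. Iterating the local $\HH^s$ bound shows that $\mathcal C$ is bounded in $\HH^s$.

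Divide the grid times in $[0,T]$ into consecutive blocks of length at most $1/\La$, with common endpoints. Their number can be bounded independently of $h$. We claim that, uniformly on each block,
\[
\|e\|_{\HH^{1/2}}=O(h^{\frac23(s-\frac12)}),\qquad\|e\|_{\HH^{3/2}}=o(1),\qquad\|e\|_{\HH^s}=O(1).
\]
These statements hold at $t=0$ by Lemma \ref{lem:start}, as $\frac23(s-\frac12)<1$. Suppose they hold at the start of a block. Then $u_h$ satisfies \eqref{H} there for small $h$, so it is defined throughout the block. The first statement follows from \eqref{one}. The second follows from \eqref{tail} on letting $h\to0$ and then $\mu\to\infty$, since the last term of \eqref{tail} tends to zero uniformly on $\mathcal C$. The third follows from the first and from \eqref{bounds} with the weight $\la^{s-3/2}$.

This proves the claim, and with it \eqref{conv}. Interpolating between the first and third statements gives \eqref{rate}.
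\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Take $s=3/2$, $E=1$ and $\eps=\eps(1)$, and fix a dyadic $\La\ge1/\beta_*$. For $L\ge1$ let $u_L(t,x)=u(Lt,Lx)$. Then $u_h(Lt,Lx)$ is the numerical solution with mesh size $h/L$ for the data $u_L[0]$.

As $L\to\infty$, the $\HH^{3/2}$ norm of a rescaled pair decreases to its homogeneous norm. So for $L\ge L_0(\uu_0)$ and small $h$, both the exact and the numerical rescaled data have $\HH^{3/2}$ norm $O(\eps_0)$. By Lemma \ref{lem:reg} the same is true of the regularized data. If $\eps_0$ is small, all three satisfy \eqref{H}. Hence $u$ and $u_h$ exist up to time $L/\La$ for every large $L$, and they are global.

Letting $L\to\infty$ in \eqref{bounds} with $m=1$ gives the uniform $\dot H^{1/2}$ bound. Using $m=m_{L\mu}$ instead gives
\begin{equation}\label{gtail}
\sup_n\bigl\|\min\{1,|\nabla|/\mu\}^{1/4}Du_h(t_n)\bigr\|_{\dot H^{1/2}}\lesssim\bigl\|\min\{1,|\nabla|/\mu\}^{1/4}Du_h(0)\bigr\|_{\dot H^{1/2}},
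\end{equation}
and \eqref{c1} gives the same bound for $\dd u$.

Now take $L=L_0+\La t_n$. By \eqref{one} and Lemma \ref{lem:start}, the rescaled error at time $t_n/L$ is $O((h/L)^{2/3})$ in $\HH^{1/2}$, uniformly in $L$. It is also bounded in $\HH^{3/2}$, so it is $O((h/L)^{1/3})$ in $\HH^1$. Undoing the scaling multiplies the energy norm by $L^{1/2}$. Therefore
\[
\|e(t_n)\|_{\dot H^1\times L^2}\lesssim(h^2L)^{1/6},
\]
which is the stated estimate. Finally, let $t_n\le T_h$ with $h^2T_h\to0$. The part of $e(t_n)$ below a fixed frequency $\mu$ tends to zero in $\dot H^{3/2}\times\dot H^{1/2}$ by the energy estimate. The part above $\mu$ is controlled by \eqref{gtail}, its continuous analogue and Lemma \ref{lem:start}. Letting $h\to0$ and then $\mu\to\infty$ finishes the proof.
\end{proof}

\end{document}
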